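\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\A}{\mathbb A}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Nm}{\mathrm N}
\newcommand{\OO}{\mathcal O}
\newcommand{\T}{\mathcal T}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Beyond endoscopy and a converse theorem with motivic twists}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a converse theorem for $\GL_n$ over a CM field in which every twist has a Galois representation. It is enough to twist by the conjugate self-dual cusp forms on $\GL_{2n}$ of one regular weight. As a result, the expected analytic properties of L-functions of Galois representations imply automorphy, in every dimension and with no condition of regularity, parity or self-duality. The proof takes a limit in a relative trace formula.
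\end{abstract}
\maketitle

\section{Introduction}

Langlands' beyond endoscopy proposal aims to produce automorphic forms from the analytic behavior of L-functions. The oldest results of this kind are converse theorems. Weil \cite{W} showed that an elliptic curve over $\Q$ is modular if the Dirichlet twists of its L-function have the expected continuation and functional equation. All the L-functions in his hypothesis are motivic. So in rank two the Hasse--Weil conjecture implies modularity, and by \cite{JPSS79} the same holds over $\Q$ in rank three.

In rank $n\geq4$ this reasoning breaks down. The converse theorems of Cogdell and Piatetski-Shapiro \cite{CPS94,CPS99} twist by cusp forms of arbitrary infinity type on smaller general linear groups. Most of these are expected to have no Galois representation, and conjectures about motives say nothing about them.

We remove this obstacle over CM fields, and by descent over totally real fields. The twists we use have \emph{larger} rank than the representation being tested, but they all have Galois representations. The form we construct may have any infinity type.

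\section{Converse theorems and beyond endoscopy}

Langlands \cite{Lan} proposed to average a trace formula against Dirichlet coefficients, so that only the forms whose L-functions have a pole survive in the limit. Sarnak \cite{Sar} suggested using the Kuznetsov formula, and Venkatesh \cite{V} carried this out. Herman \cite{H} treated the Rankin--Selberg L-function on $\GL_2$. He showed from the geometric side that an average over $m$ of products $K_{m,l}K_{m,l'}$ of Kuznetsov formulas tends to a Kuznetsov formula $K_{l,l'}$.

Now replace one factor by a sequence $a(m)$ not known to be automorphic:
\begin{equation}\label{venk}
\lim_{X\to\infty}\frac1X\sum_m g(m/X)\,a(m)K_{m,l}.
\end{equation}
If this limit is nonzero, then $a(m)$ correlates with the automorphic spectrum. Venkatesh \cite{V} used this to reprove a converse theorem for $\GL_2$. Booker, Farmer and Lee \cite{BFL} extended his result, and Blomer and Leung \cite{BL} treated $\GL_3$. These authors evaluate \eqref{venk} by Voronoi summation.

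We obtain a limit of the same kind on $\GL_n$ by averaging functional equations over a family on $\GL_{2n}$. No Kloosterman sum has to be evaluated.

\section{A converse theorem with motivic twists}

Let $E$ be a CM field, $F$ its maximal totally real subfield, and $\A$ the adeles of $E$. Fix $n\geq2$. Let $\Pi=\otimes_w\Pi_w$ be an irreducible admissible representation of $\GL_n(\A)$. We assume that each $\Pi_w$ is unitary and generic, and that the central character $\omega$ is trivial on $E^\times$. Write the partial Euler product $L^S(s,\Pi\times\widetilde\Pi)$ as $\sum b(\mathfrak a)\Nm\mathfrak a^{-s}$, so that $b(\mathfrak a)\geq0$. We assume the Rankin--Selberg bound
\begin{equation}\tag{RS}
\sum_{\Nm\mathfrak a\leq X}b(\mathfrak a)\ll X.
\end{equation}
Every unitary cuspidal representation has these properties.

For a cuspidal $\tau$, call $L(s,\Pi\times\tau)$ \emph{nice} if the completed functions $L(s,\Pi\times\tau)$ and $L(s,\widetilde\Pi\times\widetilde\tau)$ are entire, bounded in vertical strips, and satisfy
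$$L(s,\Pi\times\tau)=\epsilon(s,\Pi\times\tau)L(1-s,\widetilde\Pi\times\widetilde\tau).$$

A \emph{weight} $a$ consists of integers $a_{v,1}>\dots>a_{v,2n}$ for each infinite place $v$. Let $\tau_{a,v}$ be the representation of $\GL_{2n}(\C)$ unitarily induced from the characters $(z/\bar z)^{a_{v,i}}$. Let $\T(a)$ be the set of conjugate self-dual cuspidal representations $\tau$ of $\GL_{2n}(\A)$ with $\tau_v\cong\tau_{a,v}$ for all $v|\infty$. For a finite place $v_0$ of $F$ split in $E$, let $\T(a,v_0)$ consist of those which are supercuspidal above $v_0$.

\begin{theorem}\label{main}
There is a constant $c=c(n,E)$ with the following property. Fix a weight $a$ with all gaps $a_{v,i}-a_{v,i+1}\geq c$, and fix $v_0$. Let $\Pi$ be as above, and suppose that $L(s,\Pi\times\tau)$ is nice for every $\tau\in\T(a,v_0)$. Then there is a cuspidal automorphic representation $\pi$ of $\GL_n(\A)$ with $\pi_w\cong\Pi_w$ at every finite place $w\nmid v_0$.
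\end{theorem}

To state the consequences, identify $\overline\Q_\ell$ with $\C$. Call an $\ell$-adic Galois representation $r$ \emph{pure} of weight $m$ if it is geometric, its Weil--Deligne representations at all finite places are pure of weight $m$, and its Hodge--Tate weights satisfy Hodge symmetry. Its gamma factors are those of Serre \cite{Se}. Each $\tau\in\T(a)$ is a character twist of a regular algebraic conjugate self-dual representation. It therefore has a pure Galois representation $r(\tau)$ with distinct Hodge--Tate weights, compatible with $\tau$ at every place (see \cite[Theorem 2.1.1]{BLGGT} and \cite{Car}).

\begin{cor}\label{galois}
Let $r$ be an irreducible pure representation of $\mathrm{Gal}(\overline E/E)$ of dimension $n\geq2$. Suppose that
\begin{enumerate}
\item[(i)] $L(s,r\otimes r^\vee)$ is holomorphic on $\Re s\geq1$ apart from a simple pole at $s=1$;
\item[(ii)] for one weight $a$ as in Theorem \ref{main}, $L(s,r\otimes r(\tau))$ is nice for all $\tau\in\T(a)$.
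\end{enumerate}
Then $r$ corresponds at every finite place to a cuspidal automorphic representation.

The same conclusion holds for a representation over a totally real field, if its restrictions to all but finitely many quadratic CM extensions satisfy these hypotheses.
\end{cor}

Both hypotheses are cases of the Hasse--Weil conjecture for Galois representations, in its usual form that specifies the poles. So over CM and totally real fields that conjecture implies Langlands reciprocity for pure representations. This includes abelian varieties of any dimension. It also includes the following case.

\begin{cor}\label{artin}
An irreducible Artin representation of $\mathrm{Gal}(\overline E/E)$ that satisfies \textup{(ii)} satisfies the strong Artin conjecture.
\end{cor}

\begin{remark}
We do not prove (ii) in any case, and we make no assertion about $\pi$ at infinity.
\end{remark}

\section{Preliminaries}

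Write $G_k=\GL_k$ over $E$, $U_k$ for its upper unipotent subgroup, and $[G]=G(E)\backslash G(\A)$. We embed $G_n$ in the upper left corner of $G_{2n}$. Put $|h|=|\det h|_\A$. We write $\rho$ for right translation and $\|g\|$ for the usual adelic height. For a place $v$ of $F$ put $E_v=E\otimes F_v$, with maximal order $\OO_v$. Let $\psi$ be a nontrivial character of $\A/(E+\A_F)$, extended to $U_k(\A)$ by summing the superdiagonal entries.

Let $e_1,\dots,e_{2n}$ be the standard row vectors, put $e=e_{2n}$, and let $P\subset G_{2n}$ be the stabilizer of $e$. Throughout, $W'$ is a $K$-finite vector in the $\psi^{-1}$-Whittaker model of $\Pi$, and we assume the hypotheses of Theorem \ref{main}.

\subsection{The functional equation}
For a $\psi$-Whittaker function $W$ on $G_{2n}(\A)$ and $\chi\in C_c^\infty(\R_{>0})$, set
\begin{align*}
I(W,W',\chi)&=\int\!\!\int W\begin{pmatrix}h&&\\ b&1_{n-1}&\\&&1\end{pmatrix}W'(h)\chi(|h|)\,|h|^{1-n}\,db\,dh,\\
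J(W,W',\chi)&=\int W\begin{pmatrix}&1_n\\ h&\end{pmatrix}W'(h)\chi(|h|)\,dh.
\end{align*}
Here $h\in U_n(\A)\backslash G_n(\A)$ and $b\in M_{n-1,n}(\A)$. The integral $I$ sees only the restriction of $W$ to $P(\A)$. For $g\in G_n(\A_f)$, a change of variables gives
\begin{equation}\label{inv}
I\big(\rho(g)W,\rho(g)W',\chi(|g|\,\cdot)\big)=I(W,W',\chi).
\end{equation}

\begin{lemma}\label{fe}
If $W$ is the Whittaker function of a $K$-finite form in some $\tau\in\T(a,v_0)$, then $I(W,W',\chi)=J(W,W',\chi)$.
\end{lemma}

\begin{proof}
Let $I(s),J(s)$ be the integrals with $\chi(t)=t^{s-1+n/2}$. They converge for $\Re s\gg0$ and $\Re s\ll0$ respectively. The first is the product of the local integrals $\Psi(s,W,W';n-1)$ of \cite{JPSS83}. Replacing $h$ by $w_n{}^th^{-1}$, with $w_n$ the long Weyl element, turns the second into the product of the integrals on the other side of the local functional equation \cite[Theorem 2.7]{JPSS83}, \cite{Jac}. Niceness now shows that $I(s)$ and $J(s)$ continue to the same entire function. It is bounded in vertical strips by Phragm\'en--Lindel\"of. Apply Mellin inversion and shift the contour.
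\end{proof}

\subsection{Poincar\'e series}
Let $X=\{x\in G_{2n}:x\bar x=1\}$, an $F$-variety with the right action $x\cdot g=\bar g^{-1}xg$. It is the symmetric space $\GL_{2n}(F)\backslash\GL_{2n}(E)$. Let $Z=\{x\in X:ex=e\}$, which is stable under $P$.

We quote two facts at infinity. First, $\tau_{a,v}$ embeds in $L^2(X(F_v))$; see \cite[Theorem 1]{BP} and the remarks after it. Second, the $K$-finite functions in this subspace are $O(\|x\|^{-A})$, where $A\to\infty$ with the smallest gap of $a$ \cite[Proposition 5.1]{KK}. These are discrete series of the kind constructed by Flensted-Jensen \cite{FJ}. Call the $K$-finite subspace $\mathcal V_v$. The constant $c$ is chosen to make $A$ large in terms of $n$ and $E$.

A \emph{test function} is a product $f=\prod f_v$ on $X(\A_F)$ such that
\begin{itemize}
\item $f_v\in\mathcal V_v$ for $v|\infty$;
\item $f_v\in C_c^\infty(X(F_v))$ for finite $v$, and $f_v$ is the indicator of the integral points for almost all $v$;
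\item $f_{v_0}$ lies in a supercuspidal Bernstein component, where we identify $X(F_{v_0})$ with $\GL_{2n}(F_{v_0})$.
\end{itemize}
Put
$$\varphi_f(g)=\sum_{x\in X(F)}f(x\cdot g),\qquad \varphi^0_f(g)=\sum_{z\in Z(F)}f(z\cdot g),$$
and let $W_f$, $W^0_f$ be their $\psi$-Whittaker coefficients.

Counting lattice points in $M_{2n}(E_\infty)$ gives constants $C_1,C_2$, depending only on $n$ and $E$, such that for every compact $\Omega\subset M_{2n}(\A_f)$,
\begin{equation}\label{count}
\sum_{x\in X(F),\ (x\cdot g)_f\in\Omega}\|(x\cdot g)_\infty\|^{-C_1}\ll_\Omega\|g\|^{C_2}.
\end{equation}
So both series converge absolutely and have uniform moderate growth.

\begin{prop}\label{rtf}
For every test function, $I(W_f,W',\chi)=J(W_f,W',\chi)$.
\end{prop}

\begin{proof}
The function $\varphi_f$ is an automorphic form invariant under $\A_F^\times$. It is cuspidal by the condition at $v_0$. So it is a finite sum of vectors in irreducible cuspidal representations $\tau$. Since $f\mapsto\varphi_f$ is equivariant, each $\tau$ that occurs has the required components at infinity and above $v_0$. Unfolding the inner product with $\varphi_f$ shows that $\tau$ has a nonzero period over $\GL_{2n}/F$. Hence $\tau$ is conjugate self-dual by Flicker \cite{Fl}. Now use Lemma \ref{fe}.
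\end{proof}

\section{Expectation for the limit}

This section is motivation and is not used in the proofs. Proposition \ref{rtf} is an average of functional equations. We shall shrink the support of $f$ toward $Z$ at one prime $p$, which lets the conductor of $\tau$ grow. The integral $I$ remains a short sum. The integral $J$ becomes a long sum of coefficients of $\Pi$, weighted by averages of root numbers and coefficients of $\tau$.

These weights turn out to be the Whittaker coefficients of a fixed automorphic function on $G_n$. They play the part of $K_{m,l}$ in \eqref{venk}. So $J$ is a Rankin--Selberg average, and $I$ computes its limit. If $I\neq0$, then $\Pi$ should correlate with an automorphic representation. The freedom in $f$ should then force the local components to agree.

\section{Algebraic lemmas}

A point $x\in X$ defines an antilinear involution $c_x(\zeta)=\bar\zeta x$ on row vectors. Call a vector \emph{real} if $c_x$ fixes it. Call a linear form or map \emph{real} if it is compatible with $c_x$. The stabilizer of $x$ consists of the real elements of $G_{2n}$. The real vectors of $x\cdot g$ are those of $x$ multiplied by $g$. Also $x\in Z$ exactly when $e$ is real.

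Let $V_0=\langle e_1,\dots,e_n\rangle$. Let $X^\circ$ be the open set where $V_0\cap c_xV_0=0$. Equivalently, the upper right $n\times n$ block of $x$ is invertible. Put $Z^\circ=Z\cap X^\circ$. For $y\in V_0$, let $t(y)$ fix $e_1,\dots,e_{2n-1}$ and send $e$ to $e+y$. Finally put
$$Y=\left\{\nu=\begin{pmatrix}1_n&\\ b&u\end{pmatrix}:u\in U_n,\ \text{last row of }b\text{ zero}\right\},\qquad\psi(\nu)=\psi(u).$$
The group $R=G_n\ltimes Y$ lies in $P$ and preserves $Z^\circ$. Each $t(y)$ normalizes $Y$ and fixes $\psi$.

\begin{lemma}\label{chart}
The map $(z,y)\mapsto z\cdot t(y)$ is an isomorphism $Z^\circ\times V_0\to X^\circ$.
\end{lemma}

\begin{proof}
For $x\in X^\circ$, write $e=\zeta_1+c_x\zeta_2$ with $\zeta_i\in V_0$. Then $\zeta_2+c_x\zeta_2$ is the only real vector in $e+V_0$. Call it $e+y$. The inverse map sends $x$ to $(x\cdot t(-y),y)$.
\end{proof}

\begin{lemma}\label{orbit}
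Let $z\in Z(F)$. If $\psi$ is trivial on the stabilizer of $z$ in $U_{2n}(\A)$, then $z\in1\cdot U_{2n}(E)$.
\end{lemma}

\begin{proof}
We construct real vectors $e_i'\equiv e_i$ modulo $\langle e_{i+1},\dots,e_{2n}\rangle$, starting from $e_{2n}'=e$. Suppose $e'_{i+1},\dots,e'_{2n}$ have been found, and let $\lambda$ be a real form vanishing on them. For $t\in\A_F$, the map $\zeta\mapsto\zeta+t\lambda(\zeta)e'_{i+1}$ lies in the stabilizer, and $\psi$ takes the value $\psi(t\lambda(e_i))$ on it. Hence $\lambda(e_i)\in F$ for all such $\lambda$. So $e_i$ is real modulo the later vectors, which gives $e_i'$. Then $z=1\cdot u$, where $u$ has rows $e_i'$.
\end{proof}

\begin{lemma}\label{strata}
Let $v$ be a finite place of $F$, and let $R(E_v)$ act on $\Pi_v$ through $G_n(E_v)$. For all but countably many $s\in\C$,
$$\mathrm{Hom}_{R(E_v)}\big(C_c^\infty((Z\smallsetminus Z^\circ)(F_v))\otimes\Pi_v,\ \psi\,|\det|^s\big)=0.$$
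\end{lemma}

\begin{proof}
We use the localization principle \cite[\S6]{BZ} and Frobenius reciprocity. They reduce us to excluding, for each $z\notin Z^\circ$, a nonzero functional on $\Pi_v$ that transforms under the stabilizer $R_z$ by $\psi|\det|^s$ times a modulus character. Put $V_1=V_0\cap c_zV_0$ and $V_2=V_0+c_zV_0$. Both are stable under $c_z$, so they are free over $E_v$. The rank $j$ of $V_1$ is positive, so $V_2$ is not the whole space.

Suppose first that $e\in V_2$. Let $m$ be the largest index with $e_m\notin V_2$; then $n<m<2n$. Choose a real form $\lambda$ vanishing on $V_2$ with $\lambda(e_m)\neq0$. Every class in $V_2/V_0$ has a real representative. So for $t\in E_v$ there is a real vector $\zeta_t\equiv te_{m+1}$ modulo $V_0$. The map $\zeta\mapsto\zeta+\lambda(\zeta)\zeta_t$ lies in $Y\cap R_z$, and $\psi$ takes the value $\psi(t\lambda(e_m))$ on it. This is not $1$ for suitable $t$. Since $Y$ acts trivially on $\Pi_v$, there is no functional for any $s$.

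Suppose next that $e\notin V_2$. Write $V_0=V_1\oplus V_1'$. The sum $V_1\oplus V_1'\oplus c_zV_1'\oplus E_ve$ is direct. Given $t\in F_v^\times$ and a linear map $V_1'\to V_1$, there is therefore a real map $B$ with image in $V_1$ that extends it, kills $e$, and equals $t-1$ on $V_1$. Then $1+B\in R_z$, and $\psi$ is trivial on it.

Taking $t=1$, we see that the functional factors through the Jacquet module of $\Pi_v$ for the stabilizer of $V_1$. This module has finite length, so the scalars $t$ on $V_1$ have finitely many eigencharacters on it. The modulus character is an integral power of $|t|_{F_v}$, while $|\det(1+B)|=|t|_{F_v}^{2j}$. This leaves a countable set of $s$, which does not depend on $z$.
\end{proof}

\section{Rewriting the geometric side}

\begin{definition}
At a finite place $v\neq v_0$, we say $f_v$ is of product type if it is supported on $X^\circ$ and
$$f_v(z\cdot t(y))=f_v^Z(z)\,1_{\OO_v^n}(y),\qquad f_v^Z\in C_c^\infty(Z^\circ(F_v)).$$
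\end{definition}

Fix a finite place $p\neq v_0$ of $F$, a uniformizer $\varpi$ of $F_p$, and a test function $f$ of product type at $p$. For $k\geq0$, let $\alpha_k$ be the indicator of $\varpi^k\OO_p^n$. Define $f_k$ by replacing $f_p$ with $f_p^Z(z)\alpha_k(y)$. We study the limit
\begin{equation}\tag{L}
\lim_{k\to\infty}J(W_{f_k},W',\chi).
\end{equation}

Fourier transforms from rows $y$ to columns $\xi$ are taken with the kernel $\psi(-y\xi)$ and self-dual measures. Put $Q=|\varpi|_{E_p}^{-n}$. Then
\begin{equation}\label{alpha}
\widehat\alpha_k\geq0,\qquad\int\widehat\alpha_k=1,\qquad\widehat\alpha_k(\xi)=Q^{-k}\widehat\alpha_0(\varpi^k\xi).
\end{equation}
Let $\A^p$ denote the adeles away from $p$, and let $\varepsilon={}^t(1,0,\dots,0)$.

\begin{definition}
Let $\mathcal B$ be the space of continuous functions $\Theta(h,\xi)$ on $[G_n]\times(\A^p)^n$ with two properties. On the support of $\Theta$, both $|h|\in\R_{>0}$ and $\xi_f$ lie in compact sets. For every $M$, the function $(1+|\xi_\infty|)^M\Theta$ tends to zero at infinity. For $\Theta\in\mathcal B$ put
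\begin{align*}
\Theta^\psi(h)&=\int_{[U_n]}\Theta(uh,h^{-1}\varepsilon)\psi^{-1}(u)\,du,\\
J_k(\Theta,W')&=\int_{U_n(\A)\backslash G_n(\A)}\Theta^\psi(h)W'(h)\,\widehat\alpha_k(h_p^{-1}\varepsilon)\,|h|^{-1}dh.
\end{align*}
In the second argument of $\Theta$ the component at $p$ is dropped.
\end{definition}

For $h\in[G_n]$ and $y\in(\A^p)^n$ set
$$\Phi(h,y)=\int_{[Y]}\varphi^0_f(\nu h\,t(y))\psi^{-1}(\nu)\,d\nu,\qquad\Theta_{f,\chi}(h,\xi)=\chi(|h|)\widehat\Phi(h,\xi).$$
Neither depends on $k$.

\begin{prop}\label{geom}
We have $\Theta_{f,\chi}\in\mathcal B$ and $J(W_{f_k},W',\chi)=J_k(\Theta_{f,\chi},W')$.
\end{prop}

\begin{proof}
Only points of $X^\circ$ contribute to $\varphi_{f_k}$. By Lemma \ref{chart},
\begin{equation}\label{unf}
\varphi_{f_k}(g)=\sum_{y\in E^n}\varphi^0_{f_k}(t(y)g).
\end{equation}

We first estimate $\widehat\Phi$. Let $|h|\asymp1$, and choose $h$ to have essentially minimal height in $G_n(E)h$. We have $t(y)h=h\,t(yh)$. Folding as in \eqref{unf} gives
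$$\int|\Phi(h,y)|\,dy\ll\sup_g\sum_{x\in X^\circ(F)}|f(x\cdot g)|,$$
where $g=\nu t(y)h$, with $\nu$ and $y$ in fixed compact sets.

Let $\gamma\in G_n(E)$ be the upper right block of $x$. That of $x\cdot g$ is $m=\bar h^{-1}\gamma u$, with $u$ in a fixed compact subset of $U_n(\A)$. So $|m|\asymp1$. For a nonzero term, $m_f$ lies in a fixed compact subset of $M_n(\A_f)$. Cramer's rule then gives $\|m\|\ll\|(x\cdot g)_\infty\|^{C_3}$, with $C_3$ depending only on $n$ and $E$. Since $\bar\gamma^{-1}h=\bar u\bar m^{-1}$, we also have $\|h\|\ll\|m\|$. By \eqref{count}, the sum is
$$\ll\|h\|^{C_2-(A-C_1)/C_3}\leq\|h\|^{-1}$$
once $A$ is large. The same estimate holds for derivatives in $y_\infty$, because $\mathcal V_v$ is stable under differentiation. Integration by parts gives rapid decay in $\xi_\infty$. Smoothness of $f$ at the finite places confines $\xi_f$ to a compact set. Continuity follows by dominated convergence. Thus $\Theta_{f,\chi}\in\mathcal B$.

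Now conjugate the Whittaker integral by the rational matrix $\left(\begin{smallmatrix}&1_n\\1_n&\end{smallmatrix}\right)$. This gives
$$W_{f_k}\begin{pmatrix}&1_n\\h&\end{pmatrix}=\int_{[U_n]}\int_{(\A/E)^n}\int_{[Y]}\varphi_{f_k}(\nu t(y)uh)\,\overline{\psi(\nu)\psi(y\varepsilon)\psi(u)}\,d\nu\,dy\,du.$$
Unfold the $y$-integral to $\A^n$ using \eqref{unf}, and substitute $y'=yuh$. Then $y\varepsilon=y'h^{-1}\varepsilon$ and $dy=|h|^{-1}dy'$. The integrand depends on $y_p'$ only through $\alpha_k(y_p')$ and the character. We obtain
$$W_{f_k}\begin{pmatrix}&1_n\\h&\end{pmatrix}=|h|^{-1}\widehat\alpha_k(h_p^{-1}\varepsilon)\int_{[U_n]}\widehat\Phi(uh,h^{-1}\varepsilon)\psi^{-1}(u)\,du,$$
which proves the identity.
\end{proof}

\section{Calculation of the limit}

\begin{theorem}\label{limit}
If $f$ is of product type at $p$, then
$$\lim_{k\to\infty}J_k(\Theta_{f,\chi},W')=I(W^0_f,W',\chi).$$
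\end{theorem}

\begin{proof}
By Propositions \ref{rtf} and \ref{geom}, we must take the limit of $I(W_{f_k},W',\chi)$. For $g\in P(\A)$, the term $f_k(x\cdot g)$ is independent of $k$ when $x\in Z$. Otherwise it vanishes for large $k$. Since $|f_k|\leq|f|$, we get $W_{f_k}\to W_f^0$ pointwise on $P(\A)$.

We need a uniform majorant. Let $g\in P(E_p)$ be near $1$, and write $z\cdot t(y)g=z'\cdot t(y')$ on the support of $f_p$. The function $y'$ is analytic. It vanishes for $y=0$ and equals $y$ for $g=1$. Hence $|y'-y|\ll|g-1|\,|y|$. It follows that all the $f_k$ are invariant under a single compact open subgroup of $P(\A_f)$. By \eqref{count}, every derivative of $\varphi_{f_k}$ is $O(\|g\|^{C_2})$, uniformly in $k$.

These two facts give the usual gauge estimate \cite{JPSS79} uniformly in $k$:
$$|W_{f_k}(d\kappa)|\leq\|d\|^{C}\phi(d_1/d_2,\dots,d_{2n-2}/d_{2n-1},d_{2n-1}).$$
Here $d=\mathrm{diag}(d_1,\dots,d_{2n-1},1)$, and $\kappa$ lies in the maximal compact subgroup of $G_{2n-1}(\A)$. The function $\phi$ is compactly supported at the finite adeles and rapidly decreasing at infinity. Rankin--Selberg integrals of gauges converge for $\Re s\gg0$ \cite{JPSS83,Jac}. So dominated convergence applies.
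\end{proof}

\begin{prop}\label{nonzero}
Let $T$ be a finite set of finite places of $F$ with $v_0\notin T$. There are $W'$, $\chi$ and a test function $f$, of product type at every place of $T$, with $I(W_f^0,W',\chi)\neq0$.
\end{prop}

\begin{proof}
By Lemma \ref{orbit}, only the orbit of $1$ contributes to $W^0_f$. Up to a positive constant, $W_f^0$ is therefore the product of
$$W_{f_v}(g)=\int_{U_{2n}(F_v)\backslash U_{2n}(E_v)}f_v(1\cdot ug)\psi^{-1}(u)\,du.$$
For $\Re s\gg0$, the integral $I(s)$ of Lemma \ref{fe}, formed with $W_f^0$, is a product of local integrals $\ell_v(s,f_v,W_v')$. At almost all places $W_{f_v}$ is spherical with $W_{f_v}(1)=1$, and $\ell_v=1+O(\Nm v^{C-\Re s})$. It suffices to choose the remaining data so that no $\ell_v$ vanishes identically in $s$. A suitable $\chi$ then exists, since $I(s)$ is a Mellin transform.

\emph{Step 1: at each $v$, some allowed $W_{f_v}$ is nonzero on $P(E_v)$.} Choose a test function with $f(1)\neq0$. This is possible at infinity because $\mathcal V_v$ is a nonzero space of analytic functions, stable under differentiation. At $v_0$, restrict a supercuspidal matrix coefficient to $|\det|=1$. Shrinking the support at some other finite place makes $\varphi^0_f(1)\neq0$. The function $\varphi_f^0$ on $P(E)\backslash P(\A)$ is cuspidal, by the condition at $v_0$. Its Fourier expansion shows that $W_f^0$ is nonzero on $P(\A)$.

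\emph{Step 2: some allowed $\ell_v$ is not identically zero.} At infinity, $f_v\mapsto W_{f_v}$ is a nonzero equivariant map to Whittaker functions of moderate growth. Its image is the $K$-finite Whittaker model of $\tau_{a,v}$. The claim is then the nonvanishing of archimedean Rankin--Selberg integrals \cite{Jac}.

At a finite place, the restrictions of the $W_{f_v}$ to $P(E_v)$ span a nonzero translation-invariant space. It contains every smooth Whittaker function on $P(E_v)$ with compact support modulo $U_{2n}(E_v)$ \cite[\S5]{BZ}. Take one supported near $1$, and take $W_v'(1)\neq0$. Then $\ell_v$ is a nonzero constant.

\emph{Step 3: for $v\in T$ we may take $f_v$ of product type.} The integral $\ell_v$ depends only on the restriction of $f_v$ to $Z(F_v)$. For $\Re s\gg0$ it defines an element of
$$\mathrm{Hom}_{R(E_v)}\big(C_c^\infty(Z(F_v))\otimes\Pi_v,\ \psi\,|\det|^{1-n/2-s}\big).$$
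Suppose it vanished on $C_c^\infty(Z^\circ(F_v))\otimes\Pi_v$ for all such $s$. By Lemma \ref{strata} it would be zero for all but countably many $s$, and hence for all $s$. This contradicts Step 2.
\end{proof}

\section{Analysis of $J_k(\Theta,W')$}

In this section and the next, $\Theta\in\mathcal B$ is arbitrary and the functional equations play no role. Fix a Banach limit $\mathrm{Lim}$, that is, a positive shift-invariant extension of the limit to bounded sequences. Let $\mathcal H$ be the Hilbert space of functions on $[G_n]$ that transform by $\omega(\varpi)$ under the scalar $\varpi$ and are square integrable modulo $\varpi^\Z$.

\begin{prop}\label{xi}
The sequence $J_k(\Theta,W')$ is bounded. There is a locally square integrable map $\xi\mapsto\Xi_{W'}(\cdot,\xi)$ from $(\A^p)^n$ to $\mathcal H$ such that, for all $\Theta\in\mathcal B$,
\begin{equation}\label{rep}
\mathrm{Lim}\,J_k(\Theta,W')=\int\!\!\int_{[G_n]}\Theta(h,\xi)\,\Xi_{W'}(h,\xi)\,dh\,d\xi.
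\end{equation}
It is linear in $W'$, and for $g\in G_n(\A_f^p)$,
\begin{equation}\label{equi}
\Xi_{\rho(g)W'}(h,\xi)=\Xi_{W'}(hg,g^{-1}\xi).
\end{equation}
\end{prop}

\begin{proof}
Suppose $\Theta$ is supported where $|h|\asymp1$ and $\xi_f\in\Omega$, with $\Omega$ compact and open. Constants may depend on these ranges and on $W'$. Put $\beta(\xi)=1_\Omega(\xi_f)(1+|\xi_\infty|)^{-M}$, with $M$ large enough that $\beta$ is integrable. By Cauchy--Schwarz, $|J_k|^2\ll A_kB_k$, where
\begin{align*}
A_k&=\int_{|h|\asymp1}|W'(h)|^2\beta(h^{-1}\varepsilon)\widehat\alpha_k(h_p^{-1}\varepsilon)\,dh,\\
B_k&=\int|\Theta^\psi(h)|^2\beta(h^{-1}\varepsilon)^{-1}\widehat\alpha_k(h_p^{-1}\varepsilon)\,dh.
\end{align*}

In $A_k$ replace $h$ by $\varpi^kw_n{}^tg^{-1}$, and write $\widetilde W'(g)=W'(w_n{}^tg^{-1})$. Use \eqref{alpha} and the unramified Rankin--Selberg calculation \cite{JS} outside a large finite set $S$. This gives
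$$A_k\ll\int_{U_n(E_S)\backslash G_n(E_S)}|\widetilde W'(g)|^2(\beta\widehat\alpha_0)({}^t(e_ng))\Big(Q^{-k}\!\!\sum_{\Nm\mathfrak a\ll Q^k|g|}\!\!b(\mathfrak a)\Big)dg.$$
By (RS) the bracket is $O(|g|)$. What remains is a local Rankin--Selberg integral at $s=1$. It converges because $\Pi_S$ is unitary and generic \cite{JS}. Hence $A_k\ll1$.

The function $h\mapsto\Theta(h,h^{-1}\varepsilon)$ is left invariant under the stabilizer of $\varepsilon$ in $G_n(E)$, which is a mirabolic subgroup. Apply Bessel's inequality at each step of its Fourier expansion, and fold up. We find
$$B_k\leq\int_{[G_n]}\sum_{\eta\in E^n\smallsetminus0}\frac{|\Theta(h,h^{-1}\eta)|^2}{\beta(h^{-1}\eta)}\,\widehat\alpha_k(h_p^{-1}\eta)\,dh.$$
Siegel's mean value formula and \eqref{alpha} bound this by $O(\|\Theta/\beta\|_\infty^2)$. So $J_k\ll\|\Theta/\beta\|_\infty$, uniformly in $k$.

If $\Theta$ has compact support, the inner sum is a Riemann sum over a lattice in $(\A^p)^n$. By strong approximation these lattices become dense, uniformly for $h$ in a compact set. The sum tends to $|h|\int|\Theta|^2\beta^{-1}d\xi$. Therefore
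$$|\mathrm{Lim}\,J_k(\Theta,W')|^2\ll\int\!\!\int|\Theta(h,\xi)|^2\beta(\xi)^{-1}dh\,d\xi.$$
Both sides are continuous for the norm $\|\Theta/\beta\|_\infty$, so the bound extends to $\mathcal B$. The Riesz theorem gives \eqref{rep}, with $\beta^{1/2}\Xi_{W'}$ square integrable on $|h|\asymp1$.

The substitution $h\mapsto\varpi h$ gives $J_{k+1}(\Theta,W')=\omega(\varpi)J_k(\Theta(\varpi\,\cdot,\cdot),W')$. Shift invariance of $\mathrm{Lim}$ then shows that $\Xi_{W'}(\cdot,\xi)\in\mathcal H$. Finally, $J_k$ is unchanged when $W'$ is replaced by $\rho(g)W'$ and $\Theta$ by $|g|^{-1}\Theta(hg,g^{-1}\xi)$. This gives \eqref{equi}.
\end{proof}

\section{Reduction to a single representation}

The action in \eqref{equi} moves $\xi$ as well as $h$. So it does not say that $\Xi_{W'}(\cdot,\xi)$ is a Hecke eigenfunction. We show that the dependence on $\xi_w$ is slight for most $w$. The argument is a Hilbert space version of Elliott's dual Tur\'an--Kubilius inequality \cite{El}.

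Let $w$ be a finite place of $E$, with uniformizer $\varpi_w$ and norm $q$. Put $K_w=G_n(\OO_w)$, $d=\mathrm{diag}(\varpi_w^{-1},1,\dots,1)$ and $D=(q^n-1)/(q-1)$. The Hecke operator
$$T_w=Dq^{-(n-1)/2}\int_{K_w}\rho(\kappa d)\,d\kappa$$
acts on the spherical vector of a representation $\pi$ by the sum $\lambda_\pi(w)$ of the inverse Satake parameters.

By Langlands and M\oe glin--Waldspurger \cite{MW}, $\mathcal H$ is a direct integral of representations $\pi$ induced from discrete representations of Levi subgroups. Each such $\pi$ is described by a multiset of pairs $(\sigma_i,b_i)$, with $\sigma_i$ unitary cuspidal and $b_i\geq1$, and
$$\lambda_\pi(w)=\sum_i\lambda_{\sigma_i}(w)\big(q^{(b_i-1)/2}+q^{(b_i-3)/2}+\dots+q^{(1-b_i)/2}\big).$$
Call such a $\pi$ \emph{close to} $\Pi$ if $\sum_w|\lambda_\pi(w)-\lambda_\Pi(w)|^2/\Nm w<\infty$. This condition does not involve $p$.

\begin{lemma}\label{unique}
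At most one such $\pi$ is close to $\Pi$.
\end{lemma}

\begin{proof}
For unitary cuspidal $\sigma,\sigma'$ we have, as $s\to1^+$,
\begin{equation}\label{orth}
\sum_w\lambda_\sigma(w)\overline{\lambda_{\sigma'}(w)}\,\Nm w^{-s}=\delta_{\sigma,\sigma'}\log\frac1{s-1}+O(1).
\end{equation}
Indeed, by Jacquet--Shalika and Shahidi, the Rankin--Selberg L-function has a simple pole at $s=1$ if $\sigma\cong\sigma'$, and is otherwise holomorphic and nonzero there. The higher prime powers contribute $O(1)$ to its logarithm. This last fact is Hypothesis H, proved in general by Jiang \cite[Theorems 1.2 and 1.3]{Ji}.

Suppose two different multisets give representations close to $\Pi$. Cancel their common pairs, and let $b$ be the largest remaining $b_i$. Divide the difference of the eigenvalues by $q^{(b-1)/2}$. Since $\sum_w|\lambda_\sigma(w)|^2\Nm w^{-2}$ converges, we obtain
$$\sum_w\Big|\sum_\sigma m_\sigma\lambda_\sigma(w)\Big|^2\Big/\Nm w<\infty,$$
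with integers $m_\sigma$ not all zero. This contradicts \eqref{orth}.
\end{proof}

\begin{prop}\label{single}
If $\Xi_{W'}\neq0$, then some $\pi$ in the discrete spectrum of $\mathcal H$ is close to $\Pi$, and $\Xi_{W'}(\cdot,\xi)$ lies in $\pi$ for almost every $\xi$.
\end{prop}

\begin{proof}
Let $S$ be any finite set of places containing the infinite places and those above $p$, such that $W'$ is spherical outside $S$. Integrate $\Xi_{W'}$ against a compactly supported continuous function of the coordinates of $\xi$ in $S$. This gives an $\mathcal H$-valued function $\Gamma$ of the remaining coordinates. It is square integrable on the compact group $O=\prod_{w\notin S}\OO_w^n$. Let $\Gamma_0$ be its mean over $O$.

Fix $w\notin S$. For a sublattice $L\subset\OO_w^n$ of index $q$, let $\Gamma_L$ be the mean of $\Gamma$ over $\{\xi\in O:\xi_w\in L\}$. By \eqref{equi}, $\Gamma(\kappa\xi)=\rho(\kappa)\Gamma(\xi)$ for $\kappa\in K_w$. So $\Gamma_0$ is spherical, and $\|\Gamma_L-\Gamma_0\|$ is the same for all $D$ sublattices $L$.

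Apply \eqref{equi} to the identity $T_wW'=\lambda_\Pi(w)W'$, and average over $O$. With $L_0=d^{-1}\OO_w^n$, this gives $\lambda_\Pi(w)\Gamma_0=T_w\Gamma_{L_0}$. Hence
$$\|(T_w-\lambda_\Pi(w))\Gamma_0\|^2\leq D^2q^{1-n}\|\Gamma_{L_0}-\Gamma_0\|^2\leq2\sum_L\|\Gamma_L-\Gamma_0\|^2.$$
Now $\Gamma_L-\Gamma_0$ is the sum of the Fourier coefficients $\widehat\Gamma(\theta)$ over the $q-1$ nontrivial characters $\theta$ of $\OO_w^n/L$. Its squared norm is at most $q\sum_\theta\|\widehat\Gamma(\theta)\|^2$. Different pairs $(w,L)$ give disjoint sets of characters of $O$. Bessel's inequality yields
\begin{equation}\label{tk}
\sum_{w\notin S}\frac{\|(T_w-\lambda_\Pi(w))\Gamma_0\|^2}{\Nm w}\leq2\int_O\|\Gamma(\xi)\|^2d\xi<\infty.
\end{equation}

By \eqref{tk}, the spectral measure of $\Gamma_0$ is carried by representations close to $\Pi$. By Lemma \ref{unique} there is at most one, say $\pi$. The continuous spectrum has no atoms. So either $\Gamma_0=0$, or $\pi$ is discrete and $\Gamma_0$ lies in $\pi$. Varying $S$ and the auxiliary function proves the proposition.
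\end{proof}

\section{Matching of local components}

\begin{proof}[Proof of Theorem \ref{main}]
Let $v\neq v_0$ be a finite place of $F$, and choose $p\neq v,v_0$. Proposition \ref{nonzero} gives $f$, of product type at $p$ and $v$, with $I(W_f^0,W',\chi)\neq0$. Put $\Theta=\Theta_{f,\chi}$. By Theorem \ref{limit}, $\Xi_{W'}\neq0$. Let $\pi$ be the representation of Proposition \ref{single}. By Lemma \ref{unique}, it is independent of $v$ and of all our choices.

For $g\in G_n(E_v)$, define $f^g$ by replacing $f_v^Z(z)$ with $f_v^Z(z\cdot g)$. The factor $1_{\OO_v^n}(y)$ is left unchanged. Put $\chi^g=\chi(|g|\,\cdot)$. From the definitions,
$$W^0_{f^g}=\rho(g)W_f^0\ \text{ on }P(\A),\qquad\Theta_{f^g,\chi^g}(h,\xi)=\Theta(hg,\xi).$$
In contrast with \eqref{equi}, the variable $\xi$ does not move. Apply Theorem \ref{limit} to $f^{g^{-1}}$ and $\chi^{g^{-1}}$. With \eqref{inv} and \eqref{rep}, this gives
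\begin{equation}\label{match}
I(W_f^0,\rho(g)W',\chi)=\int\!\!\int_{[G_n]}\Theta(h,\xi)\,\Xi_{W'}(hg,\xi)\,dh\,d\xi.
\end{equation}

As a function of $g$, the left side is a smooth matrix coefficient of $\Pi_v$, nonzero at $g=1$. It is bi-invariant under some compact open subgroup $K'$. Averaging over $K'$, we may replace $\Theta$ and $\Xi_{W'}$ on the right by their $K'$-invariant parts. By Proposition \ref{single} and admissibility, the right side is then a finite sum of matrix coefficients of $\pi_v$. Its right translates therefore generate a representation that is isomorphic to $\Pi_v$ and is $\pi_v$-isotypic. Hence $\Pi_v\cong\pi_v$.

In particular $\pi$ has generic local components. A residual representation has none \cite{MW}, so $\pi$ is cuspidal.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{galois} and \ref{artin}]
Let $\Pi$ be attached to $r$ by the local Langlands correspondence, twisted by a real power of $|\det|$ to have weight zero. By purity, each $\Pi_w$ is tempered, hence unitary and generic. The central character is automorphic by class field theory. The bound (RS) follows from (i) and the Wiener--Ikehara theorem.

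The local correspondence preserves L-factors and $\epsilon$-factors of pairs. So (ii) says that $L(s,\Pi\times\tau)$ is nice for all $\tau\in\T(a)$. Apply Theorem \ref{main} with two different places $v_0$. The two resulting cuspidal representations agree by strong multiplicity one, so every finite place is covered.

Over a totally real field $F$, we obtain cuspidal representations $\pi^E$ for almost all quadratic CM extensions $E$. Any two of them have the same base change to the compositum, by strong multiplicity one. By \cite[Proposition 3.6.1]{Ra}, such a family comes, with finitely many exceptions, from a single cuspidal representation $\pi$ over $F$. Every finite place of $F$ splits in infinitely many $E$. So $\pi$ corresponds to $r$ at every finite place.

For an irreducible Artin representation, (i) follows from Brauer's theorem and the nonvanishing of Hecke L-functions on $\Re s=1$. This gives Corollary \ref{artin}.
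\end{proof}

\end{document}
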